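# On the size and shape of the critical attractive polymer in dimension $d\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the simple random walk on $\mathbb Z^d$, $d\ge2$, penalized by the Dirichlet energy of its local times. This is the repulsion–attraction polymer at the point where the two forces balance. Three questions are answered: (a) We compute the leading order of the partition function. (b) We show that the rescaled local times converge to a paraboloid supported by a ball. (c) We prove that the diameter of the polymer has exact order $n^{1/(d+1)}(\log n)^{-1/(2d+2)}$, which confirms the predicted size exponent $1/(d+1)$. The proofs combine a martingale representation of local time increments with the enumeration of Euler trails and a hole-filling iteration.

*Keywords:* random polymer, local time, martingale representation, collapse.

## 1. Introduction

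Let $S$ be a simple random walk on $\mathbb Z^d$ started at $0$, with law $\mathbf P$, and let $\ell(x)$ be the number of its visits to $x$ at times $0,\dots,n$. The repulsion–attraction polymer is the measure $d\mathbf Q_n=Z_n^{-1}\mathrm e^{-H_n}d\mathbf P$, where $\beta,\gamma>0$ and
$$H_n=\beta\sum_{i,j=0}^n\mathbf 1_{\{S_i=S_j\}}-\frac{\gamma}{2d}\sum_{i,j=0}^n\mathbf 1_{\{|S_i-S_j|=1\}}.$$
Van der Hofstad and Klenke [9] showed that this polymer stays in a bounded box if $\gamma>\beta$, and that it does not fit in a cube of side $\varepsilon n^{1/d}$ if $\gamma<\beta$. For $\gamma=\beta$ they predicted the size exponent $1/(d+1)$; see also [11, Chapter 6] and the phase diagram in [2]. The case $d=1$ was settled by van der Hofstad, Klenke and König [10]. To our knowledge the prediction has remained open for every $d\ge2$.

From now on $d\geq 2$ and $\gamma=\beta$. Summing over the nearest-neighbor edges, we have
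$$H_n=\kappa\,\mathcal E(\ell),\qquad \kappa=\frac{\beta}{2d},\qquad \mathcal E(\ell)=\sum_{\{x,y\}}(\ell(x)-\ell(y))^2 .$$
The Brownian version of $\mathcal E(\ell)$ is the $L^2$ modulus of continuity of local time, whose fluctuations under the free law were found in [5]. Deya, Nualart and Tindel [6], following [12, 14], analyze such Hamiltonians by writing them as martingales whose bracket is again a local time. The fluctuations are then Gaussian, with a variance given by that local time.

A similar picture appears for the polymer measure, in the form of a local limit estimate. If the increments of $\ell$ are Gaussian with variance of order $\ell$, then flattening them has probability about $\ell^{-1/2}$ per site. Set
$$R=n^{1/(d+1)}(\log n)^{-1/(2d+2)},\qquad h=\frac n{R^d}=R\sqrt{\log n},\qquad \Lambda=R^d\log n .$$
A profile $\ell\approx hf(\cdot/R)$ should then cost $\Lambda J(f)$, where
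$$J(f)=\kappa\int_{\mathbb R^d}|\nabla f|^2+\frac{|\{f>0\}|}{2(d+1)} .$$
For $d=1$ this is the balance found in [10]. Let $v_d$ be the volume of the unit ball, and define
$$\rho=\Big(\frac{2\kappa(d+1)(d+2)^2}{v_d^2}\Big)^{\frac1{2d+2}},\qquad \chi=\frac{v_d\rho^d}{d+2},\qquad f_*(x)=\frac{d+2}{2v_d\rho^{d+2}}(\rho^2-|x|^2)_+ .$$
Among probability densities, $J$ has minimum $\chi$, attained at $f_*$ (Lemma A.1). We obtain the following results for every $\beta>0$.

(1) The first one concerns the partition function.

**Theorem 1.1.** *We have $\lim_{n\to\infty}\Lambda^{-1}\log Z_n=-\chi$.*

(2) The second one describes the bulk of the polymer.

**Theorem 1.2.** *For each $\varepsilon>0$ there is $c>0$ such that, for $n$ large,*
$$\mathbf Q_n\Big(\min_{z\in\mathbb Z^d}\frac1n\sum_x\Big|\ell(x)-hf_*\Big(\frac{x-z}R\Big)\Big|>\varepsilon\Big)\le \mathrm e^{-c\Lambda}.$$

(3) The main result controls the whole path.

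**Theorem 1.3.** *There are $c,C>0$ such that, for $n$ large,*
$$\mathbf Q_n\Big(\rho R\le\max_{i,j\le n}|S_i-S_j|\le CR\Big)\ge1-\mathrm e^{-cR}.$$
*Moreover, if $\bar S$ is the center of mass of $S_0,\dots,S_n$, then*
$$\mathbf E_{\mathbf Q_n}\Big[\frac1{n+1}\sum_{i=0}^n|S_i-\bar S|^2\Big]\sim\frac{d}{d+4}\,\rho^2R^2 .$$

Some comments are in order.

* The proof in [10] uses the Markov structure of one-dimensional local times in the space variable, which is not available for $d\ge2$.
* Theorem 1.3 does not follow from Theorem 1.2, since a filament much longer than $R$ may cost much less than $\Lambda$. A similar difficulty arises for the walk penalized by its range [3, 8].
* We measure size by the diameter and the radius of gyration. For the end-to-end distance we get the upper bound $|S_n|\le CR$, but we do not prove a matching lower bound.

The argument has three ingredients. (a) The representation (2.1), read in the clock of the local times, gives the cost $\ell^{-1/2}$ per site, even when the path is prescribed inside a cube. (b) Counting Euler trails lets us build a path, lengthen it, or remove its outer part, at a controlled cost. (c) Removal of the outer part gives a hole-filling inequality in the sense of [17], which we iterate much as for density estimates in free boundary problems [1].

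Sections 2, 3 and 4 prove Theorems 1.1, 1.2 and 1.3, respectively. The variational problem is treated in the Appendix. Constants $c,C$ depend only on $d$ and $\beta$ unless stated otherwise, and $n$ is large.

## 2. Asymptotic behavior of the partition function

### 2.1. Martingale representation

**Notation 2.1.** For a nearest-neighbor path $\omega$ with $k$ steps, $\ell$ is its local time and $N_{xy}$ is its number of steps from $x$ to $y$. We put $q_x=\sum_yN_{xy}$, and $\nu_e=N_{xy}+N_{yx}$ for an edge $e=\{x,y\}$. The *weight* of $\omega$ is $\mathsf w(\omega)=(2d)^{-k}\mathrm e^{-\kappa\mathcal E(\ell)}$. The *cost* of a set $A$ of sites is $\Phi(A)=\sum_{x\in A}\phi(x)$, where
$$\phi(x)=\log(1+\ell(x))+\sum_{e\ni x}|\nabla_e\ell|^2+\sum_{e\ni x}\big(\sqrt{\nu_e}-\sqrt{\ell(x)/d}\big)^2 .$$
We write $\partial A$ for the edge boundary of $A$, and $\mathbf e_j$ for the basis vectors. Since $\ell$ takes integer values, $|\nabla_e\ell|\le|\nabla_e\ell|^2$.

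As in [7], place at each site a stack of independent uniform arrows, and let the walk use one new arrow at each visit. Let $\xi_{xy}(k)$ be the number of arrows pointing to $y$ among the first $k$ arrows at $x$. Then
$$\ell(y)-\mathbf 1_{\{y=0\}}-\frac1{2d}\sum_{x\sim y}q_x=\sum_{i<n}\big(\mathbf 1_{\{S_{i+1}=y\}}-\mathbf P(S_{i+1}=y\mid S_i)\big)=\sum_{x\sim y}\Big(\xi_{xy}(q_x)-\frac{q_x}{2d}\Big).\tag{2.1}$$
The middle term is a martingale with bracket proportional to $\sum_{x\sim y}q_x$. The last term expresses it through independent random walks evaluated at the local times. Prescribing $\ell$ therefore prescribes values for these walks, which has the following price.

**Lemma 2.2.** *There are a function $\pi$ and $c_0>0$, with $\pi(k)\le\min\{C(1+k)^{-1/2},(1+k)^{-c_0}\}$, such that for all finite sets $A'\subset A$ and all deterministic integers $q_x\ge0$ and $t_y$,*
$$\mathbf P\Big(\sum_{x\in A,\,x\sim y}\xi_{xy}(q_x)=t_y\ \text{ for all }y\in A'-\mathbf e_1\Big)\le\prod_{x\in A'}\pi(q_x).$$

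*Proof.* Condition on the variables $\xi_{xy}(q_x)$ with $y-x\ne\pm\mathbf e_1$. This fixes the numbers $M_x$ of arrows parallel to $\mathbf e_1$, which are independent $\mathrm{Bin}(q_x,1/d)$ variables. Conditionally, the variables $\zeta_x=\xi_{x,x-\mathbf e_1}(q_x)$ are independent with laws $\mathrm{Bin}(M_x,1/2)$.

Reveal them in order of increasing first coordinate. The equation at $x-\mathbf e_1$ determines $\zeta_x$ from variables already revealed. So the bound holds with $\pi(q_x)$ equal to the expectation of the largest atom of $\mathrm{Bin}(M_x,1/2)$. This function satisfies $\pi(0)=1$, $\pi(k)\le1-1/(2d)$ for $k\ge1$, and $\pi(k)\le C(1+k)^{-1/2}$. $\square$

We shall also use the BEST theorem [16]. Let $N$ be an array of step numbers whose in-degrees and out-degrees are those of a path from $a$ to $b$. The number of such paths with step numbers $N$ is
$$\Big(\sum_\tau\prod_{xy\in\tau}N_{xy}\Big)\prod_x\frac{(q_x-\mathbf 1_{\{x\ne b\}})!}{\prod_yN_{xy}!},\tag{2.2}$$
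where $x$ runs over the visited set and $\tau$ over its spanning trees oriented toward $b$.

### 2.2. Cost of a path outside a cube

**Notation 2.3.** Let $U$ be either a cube or the empty set. Let $U^+$ be the set of sites outside $U$ that have a (necessarily unique) neighbor in $U$.

A path not contained in $U$ is cut, at its first and last visits $a,b$ to $U^c$, into a *head*, a *body* and a *tail*. The body consists of *outer steps*, with both ends in $U^c$, and of *strands*, which are excursions from $U^+$ to $U^+$ through $U$.

A path with $k$ strands is *marked* by numbering them and giving a sign to each one. This can be done in $2^kk!$ ways. The *inner data* $D$ of a marked path are its head, its tail, and the list of its strands, each read forward or backward according to its sign. They determine $a$, $b$, the values of $\ell$ on $U$, and the number $k_x$ of strand ends at each $x\in U^+$.

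Let $\mathcal E_{\rm out}$ be the part of $\mathcal E(\ell)$ due to edges that meet $U^c$. Then $\mathsf w=\mathsf w_{\rm in}(D)\,\mathsf w_{\rm out}$, where
$$\mathsf w_{\rm out}=(2d)^{-\#\{\text{outer steps}\}}\mathrm e^{-\kappa\mathcal E_{\rm out}}.$$
Finally, set $\mathcal N(D)=\prod_{x\in U^+}(2dk_x/\mathrm e)^{k_x/2}$.

**Proposition 2.4.** *There is $c_1>0$ such that, for all $U$ and $D$,*
$$\sum\mathsf w_{\rm out}\,\mathrm e^{c_1\Phi(U^c)}\le Cn\,\mathcal N(D)\prod_{x\in U^+}(1+k_x)^3,$$
*where the sum is over the marked $n$-step paths with inner data $D$.*

*Proof.* **Step 1. Reduction to the arrows.** Fix the signs. They determine the numbers $k_x^+$ and $k_x^-$ of strands that start and end at $x$. For each $x$, fix also the order in which the strands starting at $x$ are run.

A body in the resulting class is generated by the stacks in $U^c$: start from $a$, follow the arrows, and run the next strand of $x$ whenever an arrow at $x$ points into $U$. Distinct bodies correspond to disjoint events, of probability $(2d)^{-\#\{\text{outer steps}\}-k}$. Let $\Omega$ be the union of these events. On $\Omega$ put $q_x=\ell(x)-\mathbf 1_{\{x=b\}}$ and
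$$V=\sum_{x\notin U}\log(1+\ell(x)),\qquad Y=\sum_{x\notin U}Y_x,\qquad Y_x=\sum_{y\sim x}\big(\sqrt{\xi_{xy}(q_x)}-\sqrt{q_x/2d}\big)^2 .$$
We claim that
$$\Phi(U^c)\le C(\mathcal E_{\rm out}+V+Y).\tag{2.3}$$
Let $x\notin U$ be visited. For $e=\{x,y\}\subset U^c$, the triangle inequality in $\mathbb R^2$ gives
$$\big(\sqrt{\nu_e}-\sqrt{\ell(x)/d}\big)^2\le C(Y_x+Y_y+|\nabla_e\ell|+1).$$
For any $e\ni x$ the left side is comparable to $(\nu_e-\ell(x)/d)^2/\ell(x)$, because $\nu_e\le2\ell(x)$. Since $\sum_{e\ni x}(\nu_e-\ell(x)/d)=O(1)$, the term of the edge joining $x$ to $U$ is controlled by the other terms at $x$. This proves (2.3).

**Step 2. Summation over the local times.** Fix the values $l$ of $\ell$ on $U^c$. On $\Omega\cap\{\ell=l\}$, the number of used arrows pointing to any given site is determined by $l$, $D$ and the signs. By Lemma 2.2 this event has probability at most $C\mathrm e^{-c_0V}$.

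For deterministic $q_x$ the $Y_x$ are independent. Hoeffding's and Jensen's inequalities give $\mathbf E\,\mathrm e^{\lambda Y_x}\le \mathrm e^{C\lambda}$ for small $\lambda$, uniformly in $q_x$. At most $V/\log2$ sites of $U^c$ are visited. Hence, by the Cauchy–Schwarz inequality, there is $\lambda>0$ such that
$$\mathbf E\big[\mathbf 1_{\Omega\cap\{\ell=l\}}\mathrm e^{\lambda(V+Y)}\big]\le C\mathrm e^{-c_0V/4}.$$

To count the functions $l$, explore them as follows. Reveal $l(a)$. Next reveal each $l(x)$ with $k_x\ge1$, by its difference with the known value at the neighbor of $x$ in $U$. Then, as long as possible, reveal a new site of $U^c$ by its difference with a revealed neighbor in $U^c$ where $l>0$. This determines $l$ from at most $CV$ differences, taken along distinct edges.

Let $\Theta(K)=\sum_{j\in\mathbb Z}\mathrm e^{-Kj^2}$. If the differences were drawn independently with law $\mathrm e^{-Kj^2}/\Theta(K)$, the exploration would return $l$, given $l(a)$, with probability at least $\mathrm e^{-K\mathcal E_{\rm out}}\Theta(K)^{-CV}$. As $\Theta(K)\to1$ when $K\to\infty$, a large $K$ gives
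$$\sum_l\mathrm e^{-K\mathcal E_{\rm out}-c_0V/4}\le n+1 .$$
Thus $\mathbf E[\mathbf 1_\Omega\mathrm e^{-K\mathcal E_{\rm out}+\lambda(V+Y)}]\le Cn$. Apply Jensen's inequality with the power $\min\{1,\kappa/(2K)\}$, and use (2.3). For $c_1$ small we get
$$\mathbf E\big[\mathbf 1_\Omega\,\mathrm e^{-\kappa\mathcal E_{\rm out}+c_1\Phi(U^c)}\big]\le Cn .$$

**Step 3. Summation over orders and signs.** For fixed signs, the sum in the proposition is now at most $Cn(2d)^k\prod_xk_x^+!$. Time reversal preserves $\ell$ and $\nu$, so the same bound holds with $k_x^-$. The sum is therefore at most $Cn(2d)^k\prod_x(k_x^+!\,k_x^-!)^{1/2}$.

It remains to count signs, by an inequality of the type used in [15]. For numbers $p_x\in[0,1]$, the Cauchy–Schwarz inequality gives
$$\sum_{\rm signs}\prod_xp_x^{k_x^+/2}(1-p_x)^{k_x^-/2}=\prod_{\text{strands with ends }x,y}\Big(\sqrt{p_x(1-p_y)}+\sqrt{p_y(1-p_x)}\Big)\le1 .$$
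Taking $p_x=j_x/k_x$, we see that at most $\prod_x\big[(1+k_x)\binom{k_x}{j_x}\big]^{1/2}$ choices of signs give $k_x^+=j_x$ for all $x$. Summing over $(j_x)$ yields the bound $Cn(2d)^k\prod_x(1+k_x)^{3/2}(k_x!)^{1/2}$. We conclude by Stirling's formula, since $\sum_xk_x=2k$. $\square$

Taking $U=\emptyset$ and summing over $b$, we obtain in particular
$$\mathbf E\big[\mathrm e^{-H_n+c_1\Phi(\mathbb Z^d)}\big]\le n^C.\tag{2.4}$$

### 2.3. The lower bound

**Proposition 2.5.** *We have $\log Z_n\ge-(\chi+o(1))\Lambda$.*

*Proof.* We build closed paths with $2\lfloor n/2\rfloor$ steps. If $n$ is odd we append one step, which changes the logarithm of their weights by $O(\sqrt{\log n})$.

**Step 1. A reference array.** Let $\mathbb B=\{x\in\mathbb Z^d:|x|<\rho R\}$. To each edge $e\subset\mathbb B$, with midpoint $m_e$, attach the number $1+thf_*(m_e/R)/(2d)$. Choose $t=1+o(1)$ so that these numbers add up to $\lfloor n/2\rfloor$, and round them up or down without changing their sum. Let $N^0$ take the resulting value on both orientations of $e$, and vanish on all other edges.

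The values of $N^0$ on adjacent edges differ by $O(\sqrt{\log n})$. The associated local time is $thf_*(x/R)+O(1)$, except at $O(R^{d-1})$ sites, where the error is $O(\sqrt{\log n})$. Its energy is thus $(1+o(1))\Lambda\int|\nabla f_*|^2$.

**Step 2. Perturbations with the same local time.** Let $\mathbb B'=\{x:f_*(x/R)\ge1/\log n\}$, so that $|\mathbb B'|\sim|\mathbb B|$. For $x\in\mathbb B'$ and $2\le j\le d$, consider the unit square spanned at $x$ by $\mathbf e_1$ and $\mathbf e_j$. Choose one of its two pairs $\{u,u'\}$ of opposite corners, and call the other corners $v,v'$. A *move* adds an integer $i\in[0,\sqrt{h/\log n}]$ to $N_{uv}$ and $N_{u'v'}$, and subtracts it from $N_{uv'}$ and $N_{u'v}$. It preserves all in-degrees and out-degrees.

These $2(d-1)|\mathbb B'|$ moves are linearly independent. Indeed, in a nontrivial combination, pick a square with a nonzero coefficient and with $x_1$ minimal. Its two coefficients can be read on the two orientations of $\{x,x+\mathbf e_j\}$. We thus obtain at least $(h/\log n)^{(d-1)|\mathbb B'|}$ distinct arrays $N$, all positive on the edges of $\mathbb B$.

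**Step 3. Probability of each array.** Keep a single tree in (2.2). Since $N_{xy}/q_x\ge c/\sqrt{\log n}$ on the edges of $\mathbb B$, the probability of $N$ is at least
$$\mathrm e^{-o(\Lambda)}\prod_{x\in\mathbb B}\frac{(2d)^{-q_x}q_x!}{\prod_yN_{xy}!}\ge\mathrm e^{-o(\Lambda)}\prod_{x\in\mathbb B}c\,q_x^{-(2d-1)/2}\exp\Big(-\frac{2d}{q_x}\sum_{y\sim x}\Big(N_{xy}-\frac{q_x}{2d}\Big)^2\Big),$$
by Stirling's formula. The expression in the last exponential is $O(1+\log n/q_x)$. Its sum over $\mathbb B$ is $o(\Lambda)$, because $q_x\ge ch/\log n$ on $\mathbb B'$.

Also $q_x\le Ch$ and $\log h\sim(\log n)/(d+1)$. Multiplying by the number of arrays gives the probability $\exp(-\frac12|\mathbb B|\log h-o(\Lambda))$. Together with Step 1, this yields $\log Z_n\ge-(J(f_*)+o(1))\Lambda$. $\square$

### 2.4. The upper bound

Call a path *regular* if $\Phi(\mathbb Z^d)\le C_1\Lambda$. By (2.4) and Proposition 2.5, we can fix $C_1$ so that
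$$\mathbf Q_n(\text{the path is not regular})\le\mathrm e^{-\Lambda}.\tag{2.5}$$

Let $L_0=\lfloor h/\log n\rfloor$ and $P=C_1\Lambda/L_0$, and note that $P\log n=o(R^d)$. An edge $e$ belongs to $\partial\{\ell>L\}$ for only $|\nabla_e\ell|$ integers $L$. For a regular path there is thus a smallest integer $L\in[L_0,2L_0]$ such that $A=\{\ell>L\}$ satisfies $|\partial A|\le P$. Moreover $|A|\le C_1\Lambda/\log L_0\le CR^d$.

Let $g$ be the multilinear interpolation of $(\ell-L)_+$, and set $f_\omega=h^{-1}g(R\,\cdot)$. Interpolation preserves the mass and does not increase the energy, and $|\{g>0\}|\le|A|+CP$. In addition,
$$\sum_x\min\{\ell(x),L\}\le\frac{L}{\log(1+L)}\sum_x\log(1+\ell(x))\le\frac{Cn}{\log n}.\tag{2.6}$$
Hence, uniformly over regular paths,
$$\int f_\omega=1+o(1),\qquad \Lambda J(f_\omega)\le\kappa\mathcal E(\ell)+\tfrac12|A|\log L_0+o(\Lambda).\tag{2.7}$$

**Proposition 2.6.** *For each $t>0$, the regular $n$-step paths from $0$ with $J(f_\omega)\ge t$ have total weight at most $\mathrm e^{-(t-o(1))\Lambda}$.*

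*Proof.* Group the paths according to $A$, to the restriction $l$ of $\ell$ to $A$, and to the endpoint. A finite set is determined by its edge boundary, so there are at most $n^{CP}=\mathrm e^{o(\Lambda)}$ choices for $A$ and the endpoint.

Let $A'$ be the set of $x\in A$ such that $x-\mathbf e_1$ and all its neighbors lie in $A$. Then $|A\setminus A'|\le CP$. By (2.1) and Lemma 2.2, each group has probability at most $\mathrm e^{o(\Lambda)}L_0^{-|A|/2}$. By (2.7), the paths of the group with $J(f_\omega)\ge t$ have total weight at most $\mathrm e^{-t\Lambda+o(\Lambda)}$.

It remains to count the functions $l$. Their energy $\mathcal E_A(l)$ on the edges inside $A$ is at most $C_1\Lambda$, and $A$ has at most $P$ components. Summing along a spanning forest, we find for every $\varepsilon>0$ that their number is at most
$$\mathrm e^{\varepsilon C_1\Lambda}\sum_l\mathrm e^{-\varepsilon\mathcal E_A(l)}\le\mathrm e^{\varepsilon C_1\Lambda}(n+1)^P\Theta(\varepsilon)^{|A|}=\mathrm e^{(\varepsilon C_1+o(1))\Lambda}.$$
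Since $\varepsilon$ is arbitrary, the claim follows. $\square$

*Proof of Theorem 1.1.* By (2.7) and Lemma A.1(i), every regular path satisfies $J(f_\omega)\ge\chi-o(1)$. Combine (2.5) with Propositions 2.5 and 2.6. $\square$

## 3. Shape of the local times

*Proof of Theorem 1.2.* Given $\varepsilon>0$, take $\delta$ from Lemma A.1(ii), applied with $\varepsilon/2$. By (2.5) and Propositions 2.5 and 2.6, the path is regular and $J(f_\omega)<\chi+\delta$, except with probability $\mathrm e^{-c\Lambda}$. On this event $f_\omega$ is within $\varepsilon/2$ of a translate of $f_*$ in $L^1$.

The $L^1$ distance between $g$ and the piecewise constant extension of $(\ell-L)_+$ is at most $C\sum_e|\nabla_e\ell|\le C\Lambda=o(n)$. By (2.6), replacing $(\ell-L)_+$ with $\ell$ also costs $o(n)$. Finally $f_*$ is Lipschitz with compact support, so discretizing it and rounding its center to a lattice point costs $o(n)$ as well. $\square$

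## 4. Size of the polymer

### 4.1. Reduction of the problem

**Notation 4.1.** For $z\in\mathbb Z^d$ and an integer $r\ge1$, let $\Phi_z(r)$, $M_z(r)$ and $W_z(r)$ be the sums of $\phi(x)$, $\ell(x)$ and $\ell(x)^2$ over $|x-z|_\infty>r$. For an integer $u\ge2$, put
$$\Psi=\Phi_z(r)-\Phi_z(r+3u),\qquad \Xi=\Psi+(r+3u)\Big(\frac\Psi u\Big)^{1-1/d}+\frac{W_z(r)}{u^2}.$$

Thus $\Psi$ is the cost of a shell. We shall see that $\Xi$ bounds the price of cutting the path inside this shell.

**Lemma 4.2.** *If $F=\Phi_z(r)\ge R$, then*
$$W_z(r)\le C\Big(\frac F{\log n}\Big)^{2/d}F,\qquad M_z(r)\le Cn\Big(\frac F\Lambda\Big)^{1+1/d}.$$

*Proof.* The Faber–Krahn inequality on $\mathbb Z^d$ reads $\sum g^2\le C|\operatorname{supp}g|^{2/d}\mathcal E(g)$. By reflection it holds on a half-space. It then holds on the complement of a cube, which is a union of $2d$ half-spaces.

Apply it there to $g=(\ell-F^{1/(2d)})_+$, whose support has at most $CF/\log n$ sites. This gives $\sum g^2\le C(F/\log n)^{2/d}F$. By the Cauchy–Schwarz inequality,
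$$\sum g\le CF^{1+1/d}(\log n)^{-1/2-1/d}=Cn(F/\Lambda)^{1+1/d}.$$
The function $\ell-g$ is bounded by $F^{1/(2d)}$ and is supported by $CF$ sites. Its contributions are of smaller order because $F\ge R$. $\square$

Theorem 1.3 reduces to the following hole-filling inequality.

**Proposition 4.3.** *There are $\delta,c>0$ and $K\ge1$ such that the following holds with $\mathbf Q_n$-probability at least $1-\mathrm e^{-cR}$. For all $z,r,u$ with $r+3u\le n$, $M_z(r)\le\delta n$ and $\Phi_z(r)\ge R$, we have $\Phi_z(r)\le K\,\Xi$.*

*Proof of Theorem 1.3, given Proposition 4.3.* By (2.5) and Theorem 1.2, we may assume that the path is regular, that the conclusion of Proposition 4.3 holds, and that $M_z(r_0)\le\delta n$ for some $z$, where $r_0=\lceil\rho R\rceil$.

Let $K',A_0,A_1\geq1$ be constants, to be chosen in this order, and let $\bar r=A_0R$. As long as $F_i=\Phi_z(r_i)\ge A_1R$, define $r_{i+1}=r_i+3u_i$ with
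$$u_i=\Big\lceil K'\Big(\frac{F_i}{\log n}\Big)^{1/d}+K'\bar r\Big(\frac{K'\bar r}{F_i}\Big)^{1/(d-1)}\Big\rceil .$$
Suppose that $r_{i+1}\le\bar r$. The second term of $\Xi$ is then at most $F_i/K'$. By Lemma 4.2, the third term is at most $CF_i/K'^2$. For $K'$ large, Proposition 4.3 gives $F_i\le K(F_i-F_{i+1})+F_i/2$, that is,
$$F_{i+1}\le\Big(1-\frac1{2K}\Big)F_i.\tag{4.1}$$

Conversely, suppose that $F_0,\dots,F_i$ decrease at the rate (4.1). They lie in $[A_1R,C_1\Lambda]$, so summing two geometric series gives
$$r_{i+1}-r_0\le C_2R+C_2\,\bar r\,(A_0/A_1)^{1/(d-1)},$$
with $C_2$ independent of $A_0$ and $A_1$. Take $A_0=\rho+C_2+2$, and then $A_1$ so large that the last term is at most $R$. Then $r_{i+1}\le\bar r$.

By induction, the procedure stops at some $r_i\le\bar r$ with $\Phi_z(r_i)<A_1R$. Fewer than $A_1R/\log2$ sites are visited outside the corresponding cube. Since the path is connected and meets this cube, its diameter is at most $CR$.

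The lower bound on the diameter follows from Theorem 1.2. The upper bound and Theorem 1.2 together show that the squared radius of gyration, divided by $R^2$, tends in probability to $\int|x|^2f_*=d\rho^2/(d+4)$. This ratio is bounded, except on an event of probability $\mathrm e^{-cR}$ where it is at most $n^2$. Hence its expectation converges too. $\square$

To prove Proposition 4.3 we remove the outer part of the path. This shortens the path, so we first show that length can be restored cheaply.

### 4.2. Lengthening a path

**Proposition 4.4.** *For every even $m\in[0,n/2]$,*
$$\log\frac{Z_{n-m}}{Z_n}\le C\Big(\frac{m\Lambda}n+m^{1-1/d}\sqrt{\log n}+\log^2n\Big).$$

*Proof.* **Step 1. Choice of a region.** Let $k\in[n/2,n]$, and apply Theorem 1.2 and (2.5) at length $k$. There are $c_2,c_3>0$ such that, for any fixed $\varepsilon>0$, the following holds with $\mathbf Q_k$-probability at least $1/2$. We have $\mathcal E(\ell)\le C\Lambda$, and there is a cube $B_0$ of side $\lceil4c_2R\rceil$ in which $\ell>2c_3h$ at all but $\varepsilon R^d$ sites. Call such local times *good*.

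Fix a good $\ell$ and an integer $2\le r\le c_2R$. Choose uniformly a cube $B\subset B_0$ with $r^d$ sites, and independently an integer $L\in[c_3h,2c_3h]$. Let $A=B\cap\{\ell>L\}$, and let $E$ be the set of edges inside $A$. Let $X$ be the sum of $1+|\nabla_e\ell|$ over the edges $e$ that meet an edge of $\partial A$.

The mean of $|B\setminus A|$ is at most $C\varepsilon r^d$. A given edge $e$ lies in $\partial A$ with probability at most
$$CR^{-d}\big(r^{d-1}+r^d|\nabla_e\ell|/h\big),$$
and only edges meeting $B_0$ can do so. The mean of $X$ is therefore at most
$$CR^{-d}\big(r^{d-1}\sqrt{R^d\Lambda}+r^d\Lambda/h\big)\le Cr^{d-1}\sqrt{\log n}.$$
For $\varepsilon$ small we can thus select $(B,L)$, as a function of $\ell$, such that $|E|\ge r^d/2$ and $X\le Cr^{d-1}\sqrt{\log n}$.

**Step 2. Insertion.** For each $\{x,y\}\in E$, add $1$ to both $N_{xy}$ and $N_{yx}$. The visited set and the endpoints do not change, and the tree sum in (2.2) does not decrease. Let $g_x$ be the number of edges of $E$ at $x$. By (2.2), the probability of the array is multiplied by at least
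$$\prod_{x\in A}\ \prod_{y:\{x,y\}\in E}\frac{q_x}{2d\,(N_{xy}+1)} .$$
If $g_x=2d$, the inequality of arithmetic and geometric means bounds the factor of $x$ from below by $(q_x/(q_x+2d))^{2d}\ge\mathrm e^{-C/h}$. There are at most $CX$ other sites in $A$, and each has a factor at least $c$.

The local time increases by $g$, whose gradient is bounded and is supported by the edges counted in $X$. So the energy increases by at most $CX$. In total, the logarithm of the weight of the array decreases by at most $Cr^{d-1}\sqrt{\log n}$.

The set $\{\ell>L\}$ is unchanged. The old array can thus be recovered from the new one and from $(B,L)$, which takes at most $n^C$ values. Summing over the arrays with good local time, we find $k'$ such that $k'-k$ is even, $r^d\le k'-k\le2dr^d$, and
$$\log(Z_k/Z_{k'})\le Cr^{d-1}\sqrt{\log n}+C\log n.\tag{4.2}$$
When $r=2$, every site of $A$ is an end of an edge of $\partial A$. The same estimate then holds if only the first edge of $E$ is used. So (4.2) also holds with $r=2$ and $k'=k+2$.

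**Step 3. Iteration.** Start from $k=n-m$. Apply (4.2) repeatedly with the largest $r\le c_2R$ such that $2dr^d\le n-k$. When no $r\ge2$ qualifies, use $k'=k+2$ until $k=n$.

There are at most $Cm/R^d$ steps with $r=\lfloor c_2R\rfloor$. Their total cost is at most $Cm\sqrt{\log n}/R=Cm\Lambda/n$. Each remaining step reduces $n-k$ by a fixed fraction, and these steps give the two other terms. $\square$

### 4.3. Removal of the outer part

We now take $z=0$ and $U=\{|x|_\infty\le r\}$, and allow paths to start anywhere.

**Lemma 4.5.** *Let $r+3u\le n$. Let $\omega$ be a marked $n$-step path with inner data $D$, which visits $U$ and satisfies $\Phi_0(r+3u)>0$. Then there are an even $m\in[0,M_0(r)]$ and a family of marked $(n-m)$-step paths in $\{|x|_\infty\le n+1\}$ with the following properties.*

(i) *Their inner data coincide with $D$, except that a head or tail reduced to a point may be moved.*

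(ii) *Their total weight is at least $\mathsf w_{\rm in}(D)\,\mathcal N(D)\,\mathrm e^{-C\Xi}$, where $\Xi$ is computed from $\omega$.*

*Proof.* **Step 1. Thinning the shell.** The body of $\omega$ visits every sphere $\{|x|_\infty=s\}$ with $r<s\le r+3u$. Choose $s\in(r+2u,r+3u]$ such that $\Sigma=\{|x|_\infty=s\}$ contains $j\le C\Psi/u$ visited sites. Define the cutoff
$$\theta(x)=\min\{1,(r+u+1-|x|_\infty)_+/u\}.$$

Discard the steps with an end in $\{|x|_\infty>s\}$. For every other edge $e\subset U^c$ with $\nu_e\ge1$, replace $\nu_e$ by the least positive integer that has the same parity and is at least $\nu_e\min_e\theta$. This does not increase $\nu_e$.

Let $G_0$ be the multigraph on $U^c$ formed by these edges and by the strands, each strand being regarded as one edge. Every component of $G_0$ contains a visited site of $\Sigma$. The parities of the degrees are unchanged off $\Sigma$.

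**Step 2. Reconnection.** Let $a',b'$ be the coordinatewise projections of $a,b$ on $\{|x|_\infty\le s\}$. If $a'\ne a$, the head is reduced to a point, and likewise for $b$ and the tail. Consider the multisets $T$ of edges of $\Sigma$, with multiplicities at most $2$, such that $G=G_0+T$ has an Euler trail from $a'$ to $b'$. We describe two such multisets.

First, project the discarded steps on $\Sigma$, and delete copies of edges in pairs until the multiplicities are at most $2$. This gives a $T$ whose size is at most the number of discarded steps.

Second, join by a tree in $\Sigma$ the $j$ visited sites and those of $a',b'$ that lie in $\Sigma$. A grid of lines with mesh $\lceil sj^{-1/d}\rceil$ on each face shows that $Csj^{1-1/d}$ edges suffice. The sites with the wrong parity lie on this tree and their number is even. Hence multiplicities in $\{1,2\}$ on the edges of the tree can correct all the parities.

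We take $T$ of minimal size, so that both bounds hold. In particular $|T|\le C\Xi$. Each Euler trail of $G$ from $a'$ to $b'$, completed with the head and tail, gives a marked path satisfying (i). These paths have a common local time $\ell'$ and a common length $n-m$, with $0\le m\le M_0(r)$.

**Step 3. Counting the trails.** Let $\nu'_e$ be the multiplicity in $G$ of an edge $e\subset U^c$. For the edge joining $x\in U^+$ to $U$, put $\nu'_e=k_x$. The degree of $x$ in $G$ is $\mathsf d_x=\sum_{e\ni x}\nu'_e$.

Add an auxiliary edge from $b'$ to $a'$, so that all degrees become even, say $2i_x$. Euler trails correspond to the ways of pairing the half-edges at every vertex so as to form a single circuit. There are at least $\prod_x2^{i_x-1}(i_x-1)!$ such ways. To see this classical bound, choose the pairings one vertex at a time, keeping them extendable to a single circuit. Such a circuit splits into $i_x$ excursions from the next vertex $x$, and $2^{i_x-1}(i_x-1)!$ pairings at $x$ join these excursions into one circuit.

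A marked path corresponds to $\prod_{e\subset U^c}\nu'_e!$ trails. By Stirling's formula, the sum of $(2d)^{-\#\{\text{outer steps}\}}$ over our marked paths is at least
$$\mathcal N(D)\prod_{x\in G}c\,(1+\mathsf d_x)^{-C}\mathrm e^{-I_x/2},\qquad I_x=\sum_{e\ni x}\nu'_e\log\frac{2d\,\nu'_e}{\mathsf d_x}.\tag{4.3}$$

**Step 4. Estimating the cost.** For every vertex $x$ of $G$ and every $e\ni x$, the construction gives
$$|\nu'_e-\theta(x)\nu_e|+|\ell'(x)-\theta(x)\ell(x)|\le C(1+\ell(x)/u).\tag{4.4}$$
At all other sites $\ell'=\theta\ell$. The graph $G$ has at most $C(\Psi+|T|)\le C\Xi$ vertices, and $\sum_x\log(1+\mathsf d_x)\le C\Xi$.

Since $\theta$ is $u^{-1}$-Lipschitz and equals $1$ on $U\cup U^+$, we have $\mathcal E_{\rm out}(\theta\ell)\le C(\Psi+u^{-2}W_0(r))$. By (4.4), it follows that $\mathcal E_{\rm out}(\ell')\le C\Xi$.

Next put $\bar\nu=\mathsf d_x/(2d)$. The inequality $\log t\le t-1$ gives
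$$I_x\le\sum_{e\ni x}\frac{(\nu'_e-\bar\nu)^2}{\bar\nu}\le C\sum_{e\ni x}\big(\sqrt{\nu'_e}-\sqrt{\bar\nu}\big)^2\le C\sum_{e\ni x}\big(\sqrt{\nu'_e}-\sqrt{\theta(x)\ell(x)/d}\big)^2 .$$
The last step holds because $\bar\nu$ lies between the smallest and the largest $\nu'_e$. By (4.4), we get $I_x\le C(\phi(x)+1+\ell(x)/u)$. Hence $\sum_xI_x\le C\Xi$, and (4.3) proves (ii).

Finally, suppose that $m$ is odd. As $\mathbb Z^d$ is bipartite, we must have $a'\ne a$ or $b'\ne b$. Add one outward step at this free end. Since $\ell'\le C$ near $\Sigma$, the weights change by a bounded factor, and $m$ is replaced by $m-1\ge0$. $\square$

*Proof of Proposition 4.3.* Let $\delta<1/2$. The condition $M_z(r)\le\delta n$ forces the path to visit the cube, so only $n^C$ triples $(z,r,u)$ matter. Fix one of them, and translate $z$ to the origin.

For an integer $t\ge R-1$, let $\mathcal B_t$ be the set of paths that violate the conclusion for this triple and satisfy $t\le\Phi_0(r)<t+1$. They all have $\Xi<(t+1)/K$. They also have $\Phi_0(r+3u)>0$, since otherwise $\Phi_0(r)=\Psi\le\Xi$.

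For each $D$ that arises from a marked path of $\mathcal B_t$, choose one such path and apply Lemma 4.5 to it. For this path $\prod_x(1+k_x)^3\le\mathrm e^{C\Psi}$. By Proposition 2.4, the total weight of the marked paths of $\mathcal B_t$ with inner data $D$ is at most
$$Cn\,\mathrm e^{-c_1t+C(t+1)/K}$$
times the total weight of the family given by the lemma.

Divide by $2^kk!$, where $k$ is the number of strands in $D$, and sum over $D$. A new marked path determines $D$ up to $n^C$ choices of $(a,b)$, and it has at most $n^C$ possible starting points. Therefore
$$Z_n\mathbf Q_n(\mathcal B_t)\le n^C\mathrm e^{-c_1t+C(t+1)/K}\max_mZ_{n-m}.$$
By Lemma 4.2, the maximum can be taken over the even integers
$$0\le m\le\min\big\{\delta n,\ Cn(t/\Lambda)^{1+1/d}\big\}.$$
For such $m$ we have $m\Lambda/n\le C\delta^{1/(d+1)}t$. We also have $m^{1-1/d}\le Ct^{1-1/d^2}$. Proposition 4.4 thus gives
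$$Z_{n-m}\le Z_n\exp\big((C\delta^{1/(d+1)}+o(1))\,t\big),$$
uniformly in $t\ge R-1$.

For $\delta$ small and $K$ large, we conclude that $\mathbf Q_n(\mathcal B_t)\le n^C\mathrm e^{-c_1t/2}$. Summing over $t$ and over the triples completes the proof. $\square$

## Appendix: A variational lemma

**Lemma A.1.** *Let $f\in H^1(\mathbb R^d)$ be nonnegative, with $J(f)<\infty$.*

(i) *We have $J(f)\ge\chi(\int f)^{d/(d+1)}$. If $\int f=1$, equality holds exactly for the translates of $f_*$.*

(ii) *For every $\varepsilon>0$ there is $\delta>0$ such that $|\int f-1|\le\delta$ and $J(f)\le\chi+\delta$ imply $\inf_z\|f-f_*(\cdot-z)\|_{L^1}\le\varepsilon$.*

*Proof.* (i) Let $m=\int f$ and $|\{f>0\}|=v_dt^d$. By the Pólya–Szegő inequality, the symmetric decreasing rearrangement $f^\sharp$ has no larger Dirichlet integral than $f$. Among the $H^1_0$ functions on the ball of radius $t$ with integral $m$, the Dirichlet integral is minimized only by the multiple of $t^2-|x|^2$. Thus
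$$J(f)\ge\frac{\kappa d(d+2)m^2}{v_dt^{d+2}}+\frac{v_dt^d}{2(d+1)} .$$
The right side is smallest at $t=\rho m^{1/(d+1)}$, where it equals $\chi m^{d/(d+1)}$.

In case of equality with $m=1$, we have $f^\sharp=f_*$. The Brothers–Ziemer theorem [4] states that equality in the Pólya–Szegő inequality forces $f$ to be a translate of $f^\sharp$, provided $\nabla f^\sharp\ne0$ almost everywhere on $\{0<f^\sharp<\max f^\sharp\}$. This condition holds here.

(ii) We use concentration-compactness [13]. Suppose that $\int f_k\to1$ and $\limsup J(f_k)\le\chi$. The sets $\{f_k>0\}$ have bounded measure, so $(f_k)$ is bounded in $H^1$.

If $\sup_y\int_{|x-y|\le1}f_k^2$ tended to $0$, Lions' lemma would give $f_k\to0$ in $L^p$ for some $p>2$, and hence in $L^1$. This is impossible. After translations, a subsequence therefore converges weakly in $H^1$, in $L^2_{\rm loc}$ and almost everywhere to some $f$ with mass $m\in(0,1]$.

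Let $\theta_r$ be an $r^{-1}$-Lipschitz cutoff, equal to $0$ on $\{|x|\le r\}$ and to $1$ on $\{|x|\ge2r\}$. The part of $J(f_k)$ coming from $\{|x|>r\}$ is at least $J(\theta_rf_k)-C/r$. Apply (i) to $\theta_rf_k$, and use lower semicontinuity on $\{|x|<r\}$. Letting $k\to\infty$ and then $r\to\infty$, we get
$$\chi\ge J(f)+\chi(1-m)^{d/(d+1)}\ge\chi\big(m^{d/(d+1)}+(1-m)^{d/(d+1)}\big).$$
Hence $m=1$ and $J(f)=\chi$, so $f$ is a translate of $f_*$. Scheffé's lemma gives convergence in $L^1$, which proves (ii). $\square$
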